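# The scaling limit of the signed occupation field of planar loop soups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give independent signs $\sigma$ to the clusters of a random walk loop soup of intensity $\theta\le 1/2$ on the square lattice, and let $\ell$ be its occupation field. We prove that $\sigma\ell^{1-\theta}$ converges to a multiple of the conformally invariant field $h_\theta$ of Jego, Lupu and Qian, as they conjectured. The rescaled sign field and cluster volumes also converge. We also prove their conjectured asymptotic $c|\log r|^{\theta-1}$ for the Brownian crossing probability. Finally, we show that a compact set is polar for the Brownian clusters if and only if its $\log^{1-\theta}$-capacity vanishes.

## 1. Introduction

Throughout, $\theta\in(0,1/2]$ and $\beta=1-\theta$. Let $\mathcal L_D$ be the Brownian loop soup [LW] of intensity $\theta$ in a domain $D$, normalised so that $1/2$ is critical. Two loops are in the same *cluster* if a finite chain of intersecting loops joins them. We write $A\leftrightarrow B$ if some cluster meets both $A$ and $B$.

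### Previous results

At $\theta=1/2$, the signed square root of the occupation field on a cable graph is a Gaussian free field [LJ, L1]. Its decomposition into clusters has a scaling limit [ALS]. For $\theta<1/2$ no such Gaussian description is available.

Jego, Lupu and Qian [JLQ2] constructed a continuum substitute for the free field. Let $D$ be bounded and simply connected, enumerate the clusters as $\mathcal C_1,\mathcal C_2,\dots$, and give them independent symmetric signs $\sigma_k$. Put
$$Z_r=\mathbb P(e^{-1}\partial\mathbb D\leftrightarrow r\mathbb D\text{ in }\mathcal L_{\mathbb D}).$$
By [JLQ2, Theorems 1.9 and 1.10], the measure $Z_r^{-1}\mathbf 1\{d(x,\mathcal C_k)\le r\}\,dx$ converges in probability as $r\to0$ to a nondegenerate measure $\nu_k$, and their field is $h_\theta=\sum_k\sigma_k\nu_k$. Three questions remained open.

1. **The lattice limit.** It is conjectured in [JLQ2, §1.5] that $h_\theta$ is, up to a constant, the limit of the signed discrete occupation field raised to the power $1-\theta$.
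2. **The crossing probability.** It was proved in [JLQ1] that $Z_r=|\log r|^{-\beta+o(1)}$, and conjectured that $Z_r\sim c|\log r|^{-\beta}$. The best known result is $Z_r\asymp|\log r|^{-\beta}$, due to Enguehard [E] and independently Cai and Gao [CG]. The latter report a third proof by Cai, Liu, Qian, Sun and Wu.
3. **Polar sets.** These were characterised up to an arbitrarily small error in the exponent in [JLQ1]. Enguehard proved that positive $\log^\beta$-capacity implies non-polarity, and noted that the converse is open even for $\theta=1/2$.

We settle all three.

### New results

Let $\mathbb G_N\subset\mathbb C$ be the union of the edges of $N^{-1}\mathbb Z^2$. We consider two discrete models.

* The *lattice model* is the continuous-time random walk loop soup, including loops with no jumps [LJ].
* The *cable model* is the loop soup of Brownian motion on $\mathbb G_N$ [L1].

In both, $\ell_x$ is the total local time at the vertex $x$, normalised so that the walk's holding times have mean $\pi/2$. Clusters receive independent symmetric signs, and $\sigma_x$ is the sign of the cluster of $x$.

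Let $D_N\subset D$ be the complement in $\mathbb G_N$ of a subgraph. We assume that for each compact $F\subset D$ we have $F\cap\mathbb G_N\subset D_N$ for large $N$. Functions on the vertices of $D_N$ are extended to be constant on the dual squares, and zero elsewhere.

**Theorem 1 (scaling limit).** *Let $D$ be bounded and simply connected. The limit $c_*=\lim_{r\to0}|\log r|^\beta Z_r$ exists in $(0,\infty)$. In either discrete model, the signed soups in $D_N$ can be coupled with the signed Brownian soup so that*
$$\frac{\sigma_x\ell_x^{\beta}}{\Gamma(2-\theta)}\longrightarrow c_*h_\theta,\qquad (\log N)^\beta\sigma_x\longrightarrow c_*h_\theta$$
*in probability in $H^{-\alpha}(\mathbb C)$, for every $\alpha>0$.*

*Moreover, for each $k$ there is a discrete cluster $\mathcal C_k^N$ such that, in probability, $\mathcal C_k^N\to\overline{\mathcal C_k}$ in Hausdorff distance and, weakly,*
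$$\frac1{\Gamma(2-\theta)N^2}\sum_{x\in\mathcal C^N_k}\ell_x^\beta\,\delta_x\to c_*\nu_k,\qquad \frac{(\log N)^\beta}{N^2}\sum_{x\in\mathcal C_k^N}\delta_x\to c_*\nu_k .$$

In particular, $c_*\nu_k$ is the Minkowski content of $\mathcal C_k$ in the explicit gauge $r^2|\log r|^{1-\theta}$.

**Theorem 2 (exact crossing asymptotics).** *Let $U\subset\mathbb D$ be a simply connected domain containing $0$. For the soup $\mathcal L_{\mathbb D}$, the limit*
$$c_U=\lim_{r\to0}|\log r|^{\beta}\,\mathbb P(\partial U\leftrightarrow r\mathbb D)$$
*exists. It is positive when $U=R\mathbb D$ with $R<1$. Uniformly in $U$, with $\mathrm{CR}$ the conformal radius,*
$$c_U=\frac{\sin\pi\theta}{\pi\beta}\,|\log \mathrm{CR}(0,U)|^\beta+O(1).$$

Assuming that this limit exists, [CG, Remark 1.6] expresses $c_U$ through the Malliavin–Kontsevich–Suhov measure. That formula is now unconditional.

Let $1/\mathrm{Cap}(A)$ be the infimum of $\iint\log^\beta(e+|x-y|^{-1})\,\nu(dx)\nu(dy)$ over probability measures $\nu$ on $A$.

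**Theorem 3 (Kakutani criterion).** *Let $D$ be a bounded domain and $A\subset D$ compact. Then $A$ meets the closure of a cluster of $\mathcal L_D$ with positive probability if and only if $\mathrm{Cap}(A)>0$.*

### Method

Let $T$ be the logarithmic depth to which the clusters attached to a given set approach a point. We show that
$$u(v)=\mathbb E[v^\beta-(v-T)_+^\beta]$$
has an integrable derivative, uniformly in the geometry and the mesh. This single function links all scales. At the lattice scale it is exactly a moment of $\ell_x^\beta$. At macroscopic scales it determines the crossing probability. A second moment argument then turns this relation between expectations into a relation between random measures.

A truncated form of $u$ appears in [CG, Theorem 1.2], where the existence of its limit is left open. The proof of Theorem 3 is modelled on capacity criteria for trees [Ly, PP].

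## 2. Preliminaries

We treat the lattice, cable and Brownian models together, the last being $N=\infty$. Loops are identified with their traces. In the discrete models, $x$ and $y$ denote vertices, and discs $B(x,r)$ are replaced by lattice approximations. In the lattice model, all closed sets are subgraphs.

We write $\mu$ for the loop measure and $\mathcal L_O$ for the loops of the soup contained in $O$. We freely use the FKG inequality and the Mecke formula for Poisson processes. Constants depend only on $\theta$, except that in Sections 5 and 6 they may depend on $D$ and a test function.

### Potential theory

Let $g_O$ be the Green function of a bounded open set $O$, normalised to have singularity $\log(1/|x-y|)$. On the lattice it is $\pi/2$ times the expected number of visits. Put $\rho_O(x)=g_O(x,x)-\log N$ in the discrete models and $\rho_O(x)=\log\mathrm{CR}(x,O)$ in the Brownian model. If $x\notin O$, put $\rho_O(x)=-\log N$.

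If $O^c$ is connected, then
$$\rho_O(x)=\log\big(d(x,O^c)+1/N\big)+O(1),\tag{1}$$
$$g_O(x,z)=\rho_O(x)-\log(|x-z|+1/N)+O(1)\quad\text{for }|x-z|\le \tfrac12d(x,O^c).\tag{2}$$
These follow from Koebe's theorem, or from the potential kernel and Beurling estimates [LL]. We also use Harnack's inequality: for $1/N\le r\le R/2$, a nonnegative harmonic function in $B(x,R)$ varies by a factor $1+O(r/R)$ on $B(x,r)$.

### Loop identities

**(L1)** [LJ, L1] For the discrete soup in $O$, the variable $\ell_x/g_O(x,x)$ is Gamma$(\theta)$. The loop measure in $O$ satisfies $\mu(\ell_x)=g_O(x,x)$ and $\mu(\ell_x\ell_y)=g_O(x,y)^2$.

**(L2)** [LJ], [Du, §2] Let $\Lambda_O(F,F')$ be the mass of loops in $O$ that meet two disjoint closed sets $F$ and $F'$. Then
$$\Lambda_O(F,F')=\sum_{n\ge1}\tfrac1n\operatorname{tr}P^n=-\log\det(I-P).$$
Here $P(y,\cdot)$ is the sub-probability law of the point where the process from $y$, killed outside $O$, first hits $F'$ after visiting $F$.

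**(L3)** Let $S\supset O^c$ be closed and connected. Let $K$ be the closure of the union of $S$ and the clusters of $\mathcal L_O$ that meet $S$. Given $K$, the loops avoiding $K$ form a soup in $K^c$ [SW, L1].

Taking this closure does not change which loops hit the set, up to $\mu$-measure zero. Indeed, on reaching a point of $K$, a planar Brownian path immediately encircles it, and a cable path immediately covers a neighbourhood of it.

### Facts about clusters

The *filling* of a cluster is the union of its closure and the bounded components of the complement of that closure. A cluster *encloses* every subset of its filling.

**(C1)** [SW] In a simply connected domain, the Brownian clusters have pairwise disjoint closures, which are compact in the domain. Each is enclosed by an outermost cluster. For $\eta>0$, only finitely many clusters of diameter greater than $\eta$ meet a given compact set. Also, $\mathbb P(R\partial\mathbb D\leftrightarrow r\mathbb D\text{ in }\mathcal L_{\mathbb D})\to0$ as $r\to0$ [JLQ1].

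**(C2)** [LT, BCL] The soups can be coupled so that the following holds almost surely. In each rational rectangle and for each rational $\varepsilon>0$, the Brownian and discrete loops of diameter greater than $\varepsilon$ are eventually in a bijection $\omega\mapsto\omega^N$, with $\omega^N\to\omega$ uniformly. For large $N$, two such discrete loops intersect exactly when their limits do, and $\omega^N\subset D_N$ exactly when $\omega\subset D$.

**(C3)** In the half-plane $\mathbb H$, the outer boundary of the outermost cluster surrounding a point $z$ converges in law, in both discrete models [L2, Theorem 1.1]. In particular its diameter $\Delta^N(z)$ converges in law to the Brownian diameter $\Delta(z)$. The Brownian cluster is approximated by finite subclusters surrounding $z$, which are stable under small perturbations [BCL]. So $\liminf\Delta^N(z)\ge\Delta(z)$ in any coupling as in (C2). Hence $\Delta^N(z)\to\Delta(z)$ in probability.

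## 3. Convergence of all clusters

We first extend (C3) to nested clusters in a general domain. A *limit continuum* is a subsequential Hausdorff limit $\Pi$ of paths $\Pi_N$, each covered by finitely many loops of the discrete soup in $D_N$.

**Proposition 4.** *Every sequence $N\to\infty$ has a subsequence along which, almost surely, every limit continuum that meets $D$ and is not a point lies in the closure of a single cluster of $\mathcal L_D$.*

*Proof.* We may assume $\overline D\subset\mathbb H$. We use Sierpiński's theorem: a continuum covered by countably many disjoint closed sets lies in one of them.

*Step 1: small Brownian loops form small clusters.* By (C1), there is $M$ such that an annulus of ratio $M$ is crossed with probability less than one by the loops in the concentric disc of twice its outer radius. The event that, for every $\varepsilon$, loops of diameter at most $\varepsilon$ cross this annulus is a tail event. It therefore has probability zero. A connected set of diameter at least $\eta$ in a bounded region crosses one of finitely many such annuli. So in a bounded region, the maximal diameter of a cluster of loops of diameter at most $\varepsilon$ tends to $0$ with $\varepsilon$.

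*Step 2: finite modifications.* Fix a rational $\varepsilon>0$ and a rational rectangle in $\mathbb H$. Delete each loop of diameter greater than $\varepsilon$ in the rectangle with probability $1/2$, and add an independent soup of such loops with intensity $\theta/2$. Use the same coins for matched loops, and couple the added loops as in (C2). This preserves the law of each soup.

We can thus choose a subsequence along which, almost surely, all these countably many resampled soups satisfy (C1), (C2), and $\Delta^N(z)\to\Delta(z)$ for rational $z$. By Fubini's theorem, for almost every original configuration these properties survive the deletion of any finite set of loops. They also survive such a deletion followed by the insertion of almost any loop. Fix such a configuration, and suppose that $\Pi$ is a counterexample.

*Step 3: shrinking $\Pi$.* By Sierpiński's theorem, $\Pi$ contains a point $z\in D$ that lies in no cluster closure. By passing to subpaths that start near $z$, we may assume that $\Pi$ is a nondegenerate compact subset of $D$ containing $z$.

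We may also assume that *the closure of every cluster of $\mathcal L_D$ enclosing $\Pi$ is disjoint from $\Pi$*. Indeed, let $Z$ be the union of these finitely many closures. If $\Pi$ meets $Z$, run the paths from near $z$ until they reach distance $\delta$ from $Z$. Only finitely many other clusters enclose $z$ and have diameter at least $d(z,Z)/2$. Their fillings miss $Z$, since otherwise they would enclose $\Pi$. For small $\delta$, none of them encloses the new continuum.

*Step 4: deletion.* Call a cluster of $\mathcal L_D$ *kept* if its closure meets $\Pi$. The kept clusters stay at positive distance from $\partial D$. Take a rectangle containing all loops of $\mathcal L_{\mathbb H}$ that meet them, and all clusters of $\mathcal L_{\mathbb H}$ that enclose $\Pi$. In this rectangle, delete every loop of diameter greater than $\varepsilon$ that is not in a kept cluster.

For small $\varepsilon$, the kept clusters are whole clusters of the modified half-plane soup. They do not enclose $\Pi$, by Step 3. By Step 1, no other cluster does either. Each deleted loop either leaves $D$ or misses $\Pi$. So for large $N$, the path $\Pi_N$ still lies in one discrete cluster.

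*Step 5: insertion.* By Sierpiński's theorem again, some $z'\in\Pi$ is enclosed by no cluster of the modified soup. Insert a very small loop $\omega$ winding around $z'$. By (C1), its cluster is outermost and has diameter less than $\operatorname{diam}\Pi$. But $\omega^N$ meets $\Pi_N$ for large $N$ along the sequence defining $\Pi$. For rational $z''$ close to $z'$, this gives
$$\limsup\Delta^N(z'')\ge\operatorname{diam}\Pi>\Delta(z''),$$
which contradicts Step 2. ∎

Let $\mathcal C_k^N$ be the discrete cluster of $\omega^N$, where $\omega$ is the largest loop of $\mathcal C_k$. Proposition 4 and (C2) give
$$\mathcal C_k^N\to\overline{\mathcal C_k}\quad\text{in Hausdorff distance, in probability.}\tag{3}$$

Now apply Proposition 4 in the unit disc, use the last statement of (C1), and rescale. For each $M_0>2$ we obtain $M$ and $r_0$ such that, in all three models,
$$\mathbb P\big(B(x,r/M)\leftrightarrow\partial B(x,r)\text{ in }\mathcal L_{B(x,M_0r)}\big)\le\tfrac12\qquad\text{if }rN\ge r_0.\tag{4}$$

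## 4. The basic estimate

Let $O$ be a bounded open set with connected complement, let $x\in O$, and let $S$ and $K$ be as in (L3). For a closed connected set $F\supset O^c$, define its *depth*
$$T(F)=\rho_O(x)-\rho_{F^c}(x).$$
Put $T_0=T(S)$, $T=T(K)$ and $g=g_O(x,x)$, with $g=\infty$ in the Brownian model. Then $T_0\le T\le g$, and $T=g$ exactly when $x\in K$. Define
$$u(v)=\mathbb E\big[v^\beta-(v-T)_+^\beta\big]=\int_0^v\beta(v-s)^{-\theta}\,\mathbb P(T>s)\,ds.\tag{5}$$

A Gamma$(\theta)$ variable has $\beta$-th moment $1/\Gamma(\theta)$. In the discrete models, (L1) and (L3) therefore give
$$\mathbb E[\ell_x^\beta;\,x\in K]=\frac{g^\beta-\mathbb E[(g-T)^\beta]}{\Gamma(\theta)}=\frac{u(g)}{\Gamma(\theta)}.\tag{6}$$

To a depth $v$ we associate the radius $r=e^{\rho_O(x)-v}$ and the closed disc $B=\overline B(x,r)$. In the discrete models, $rN=e^{g-v}$. By (1),
$$v-T(F)=\log\frac{d(x,F)+1/N}{r}+O(1).\tag{7}$$

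**Lemma 5.** *There is $L_0$ such that, if $rN\ge10$ and $v-T(F)\ge L_0$, then*
$$\Lambda_O(F,B)=\log\frac{v}{v-T(F)}+O\Big(\frac1{v-T(F)}\Big).$$

*Proof.* Let $P$ be the kernel in (L2), with $F'=B$. Put $\pi=P(x,\cdot)$, $p=\pi(B)$ and $\varepsilon=e^{-(v-T(F))}$.

The functions $y\mapsto P(y,A)$ and $y\mapsto1-P(y,B)$ are nonnegative and harmonic off $F$. By (7) and Harnack's inequality, on $B$ we have $P=\mathbf 1\otimes\pi+E$, where
$$|E(y,dz)|\le C\varepsilon\,\pi(dz),\qquad |E\mathbf 1|\le C\varepsilon(1-p).$$
In particular $|\operatorname{tr}E^n|\le(C\varepsilon)^n$. The determinant formula for a rank-one perturbation gives
$$\det(I-P)=\det(I-E)\,\big(1-\pi(I-E)^{-1}\mathbf 1\big)=(1-p)(1+O(\varepsilon)).$$

The strong Markov property and (2) give
$$T(F)=\int\pi(dz)\,g_O(z,x)=p\,(v+O(1)).$$
Hence $1-p=(v-T(F)+O(1))/(v+O(1))$, and the lemma follows from (L2). ∎

**Proposition 6.** *There are constants $C,L$, independent of $O,S,x,N$, such that*
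$$|u(v)-T_0^\beta|\le C\qquad(T_0\le v\le g),\tag{8}$$
$$\mathbb P(T\ge v)\le C(1+T_0)^\beta v^{-\beta}\qquad(v>0),\tag{9}$$
$$|u(w)-u(v)|\le C(1+T_0)^\beta v^{-\theta}\qquad(T_0+L\le v\le w\le g).\tag{10}$$

*Proof.* Choose $M_0$ so large that Lemma 5 applies to $F=B(x,M_0r)^c$ whenever $B(x,M_0r)\subset O$. Take $M,r_0$ from (4). Then take $L\ge L_0$ so large that $T_0+L\le v\le g-L$ implies $rN\ge\max(r_0,10)$ and $S\cap B(x,M_0r)=\emptyset$. Consider such a $v$.

*An exact identity.* Define $K'$ like $K$, but using only the loops that avoid $B$. Put $q=\mathbb P(T(K')>v-L)$.

The event $\{T\le v-L\}$ occurs exactly when $T(K')\le v-L$ and no loop meets both $K'$ and $B$. In that case $K=K'$. The loops meeting $B$ are independent of $K'$, so the second condition has conditional probability $e^{-\theta\Lambda_O(K',B)}$. Therefore
$$\mathbb E\big[e^{\theta\Lambda_O(K,B)};\,T\le v-L\big]=1-q.$$
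By Lemma 5, this becomes
$$v^{-\theta}(1-q)=\mathbb E\big[(v-T)^{-\theta}+O\big((v-T)^{-1-\theta}\big);\,T\le v-L\big].\tag{11}$$

*A bound on $q$.* Let $\mathcal A$ be the event that no chain of loops, each meeting $B$, joins $\partial B$ to $B(x,r/M)$. It is independent of $K'$.

The event $\mathcal A$ occurs if no loop meets both $B$ and $B(x,M_0r)^c$, and the crossing in (4) fails. These two events are independent, so Lemma 5 gives $\mathbb P(\mathcal A)\ge cv^{-\theta}$.

On $\mathcal A$, the set $K$ does not enter $B(x,r/M)$. By (7), $T\le v+L_1$ for a constant $L_1$. Since $T\ge T(K')$, we obtain
$$c\,v^{-\theta}q\le\mathbb P(v-L<T\le v+L_1).\tag{12}$$

*Integration.* The function $u$ is absolutely continuous, with
$$u'(v)=\beta\big(v^{-\theta}-\mathbb E[(v-T)^{-\theta};\,T<v]\big).$$
By (11) and (12),
$$|u'(v)|\le C\,\mathbb E[\kappa(v-T)],\qquad \kappa(s)=|s|^{-\theta}(1+|s|)^{-1}.$$
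Since $\int_s^\infty \kappa\le C(1+s_+)^{-\theta}$, Fubini's theorem gives
$$|u(w)-u(v)|\le C\,\mathbb E\big[(1+(v-T)_+)^{-\theta}\big]\tag{13}$$
for $T_0+L\le v\le w\le g-L$. The bound extends to $w\le g$: over the remaining interval of length at most $L$, each of the two terms of $u'$ has integral bounded by the right side of (13).

For $T_0\le v\le T_0+L$ we have $v^\beta-L^\beta\le u(v)\le v^\beta$. Together with (13), this proves (8). Next, (9) follows from $v^\beta\mathbb P(T\ge v)\le u(v)$, and is trivial outside $[T_0,g]$. Finally, split (13) according to whether $T\ge v/2$, and use (9) and $\theta\le\beta$. This proves (10). ∎

In the Brownian model, (10) shows that $u(g):=\lim_{v\to\infty}u(v)$ exists. In all three models, put
$$a=\frac{u(g)}{\Gamma(\theta)\Gamma(2-\theta)}=\frac{\sin\pi\theta}{\pi\beta}\,u(g).$$

**Proposition 7.** *Fix $L'<\infty$. As $t\to\infty$,*
$$t^\beta\,\mathbb P(T\ge t)-a\to0,$$
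*uniformly over all $(O,S,x,N)$ with $T_0\le L'$ and $g\ge t$.*

*Proof.* Take a sequence of such data with $t_n\to\infty$, and put $F_n(s)=t_n^\beta\mathbb P(T>st_n)$. These functions are nonincreasing, and bounded by a multiple of $s^{-\beta}$ by (9). Along a subsequence, $F_n\to F$ almost everywhere, $a_n\to a_\infty$, and $g_n/t_n\to w_*\in[1,\infty]$.

By (5), (10) and dominated convergence,
$$\int_0^w\beta(w-s)^{-\theta}F(s)\,ds=\Gamma(\theta)\Gamma(2-\theta)\,a_\infty\qquad(0<w<w_*).$$
Convolving with $w^{\theta-1}$ gives $\int_0^wF=a_\infty w^\theta/\theta$. By monotonicity, $F_n(s)\to a_\infty s^{-\beta}$ for every $s<w_*$. This proves the claim if $w_*>1$, and the upper bound if $w_*=1$.

Suppose $w_*=1$, so that the model is discrete. Let $\varphi(s)=(1+\lambda(1-s))^{-\theta}$ with $\lambda>0$. By (L1) and (L3),
$$\mathbb P(T\ge t)\ge\mathbb E[1-e^{-\lambda\ell_x/g};\,x\in K]=\mathbb E[\varphi(T/g)]-\varphi(0)=\int_0^1\varphi'(s)\,\mathbb P(T>sg)\,ds.$$
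Fatou's lemma gives $\liminf t_n^\beta\mathbb P(T\ge t_n)\ge a_\infty(1-\varphi(0))$. Now let $\lambda\to\infty$. ∎

**Proof of Theorem 2.** Take $O=\mathbb D$, $S=U^c$ and $x=0$. Then $T_0=|\log\mathrm{CR}(0,U)|$ and $T=-\log d(0,K)+O(1)$. Proposition 7 gives the limit $c_U=a$, and (8) gives its estimate. Positivity for discs is the lower bound in [E, Theorem 1.1]. ∎

## 5. Moment bounds

In Sections 5 and 6 the model is discrete. Fix $10/N\le s\le1$ and put $b=1+\log(1/s)$. Let $\bar Y_x(s)$ denote any of the increasing random variables
$$\ell_x^\beta\,\mathbf 1\{x\leftrightarrow\partial B(x,s)\},\qquad t^\beta\,\mathbf 1\{d(x,\mathcal C)\le e^{-t}\text{ for some cluster }\mathcal C\text{ meeting }\partial B(x,s)\}.$$
Here $1\le t\le\log N$, and the last indicator is taken to be $1$ if $e^{-t}\ge s$.

For a loop $\omega$, put $U_x(\omega)=\log_+\big(1/(d(x,\omega)+1/N)\big)$. Let $V_x$ be the supremum of $U_x$ over the loops of the soup not contained in $B(x,s)$.

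**Lemma 8.** *There are $C,M_1$ such that, for $x,y\in D$ with $|x-y|\ge3s$ and for $p\ge M_1b$,*
$$\mathbb E[\bar Y_x(s)]\le Cb,\qquad \mathbb E[\bar Y_x(s)\bar Y_y(s)]\le Cb^2,\qquad\mathbb E[\bar Y_x(s);\,V_x\ge p]\le Cb^2p^{-\theta}.$$

*Proof.* By monotonicity we may replace $D_N$ by a fixed large disc.

Condition on the loops not contained in $O=B(x,s)$. Let $S$ be their union with $O^c$, and let $\ell_x^{\rm out}$ be their local time at $x$. By (1), $T_0\le V_x+C$. We claim that
$$\mathbb E[\bar Y_x(s)\mid\text{loops}\not\subset B(x,s)]\le C\big(b+V_x^\beta+(\ell_x^{\rm out})^\beta\big).\tag{14}$$
For the first variable this follows from (6), (8) and the subadditivity of $z\mapsto z^\beta$. For the second it is trivial if $t\le Cb$. Otherwise the event forces $T\ge t/2$, and (9) applies.

Let $\mathcal X$ be the set of loops not contained in $B(x,s)$. For $p,q\ge M_1b$ with $M_1$ large,
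$$\mu(\mathcal X,\,U_x\ge p)\le \frac{Cb}p,\qquad\mu(U_x\ge p,\,U_y\ge q)\le\frac{Cb^2}{pq},\tag{15}$$
$$\mu(\ell_x;\mathcal X)\le Cb,\qquad\mu(\ell_x;\,U_y\ge q)\le\frac{Cb^2}q,\qquad\mu(\ell_x\ell_y)\le Cb^2.\tag{16}$$
To see this, note that by (2) a walk started at distance at least $s/2$ from $x$ hits $\{z:|z-x|+1/N\le e^{-p}\}$ with probability at most $Cb/p$. So the kernels in (L2) for the two events in (15) have masses at most $Cb/p$ and $Cb^2/(pq)$. By Harnack's inequality, $\operatorname{tr}P^n$ is at most the $n$-th power of a constant times this mass. This proves (15).

By (L1), the first two quantities in (16) equal the expected value of $g(\cdot,x)$ at the point where the walk from $x$ hits the relevant set. That value is at most $Cb$, and in the second case the hitting probability is at most $Cb/q$. The third quantity is $g(x,y)^2$.

The right side of (14) is at most $C(b+\sum_\omega\xi_x(\omega))$, where
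$$\xi_x=\big(U_x^\beta\mathbf 1\{U_x\ge M_1b\}+\ell_x\big)\mathbf 1_{\mathcal X}.$$
Since $\beta<1$, integrating (15) and (16) gives $\mu(\xi_x)\le Cb$ and $\mu(\xi_x\xi_y)\le Cb^2$. The first bound of the lemma follows.

The soups in $B(x,s)$ and $B(y,s)$ are independent, so
$$\mathbb E[\bar Y_x\bar Y_y]\le C\big[(b+\theta\mu(\xi_x))(b+\theta\mu(\xi_y))+\theta\mu(\xi_x\xi_y)\big]\le Cb^2.$$

The last bound follows from (14), the tail bound $\mathbb P(V_x\ge p)\le Cb/p$, and Hölder's inequality
$$\mathbb E[(\ell_x^{\rm out})^\beta;V_x\ge p]\le(\mathbb E\ell_x^{\rm out})^\beta\,\mathbb P(V_x\ge p)^\theta.\qquad∎$$

For pairs at distance $O(1/N)$ we use instead the trivial second moment bound $C\log^2N$.

## 6. Proof of Theorem 1

The constant $c_*$ exists by Theorem 2. For a discrete cluster $\mathcal C$, let $Y_x(\mathcal C)$ be either
$$\frac{\ell_x^\beta\,\mathbf 1\{x\in\mathcal C\}}{\Gamma(2-\theta)}\qquad\text{or}\qquad(\log N)^\beta\mathbf 1\{x\in\mathcal C\}.$$
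Put also $Y_x^t(\mathcal C)=t^\beta\mathbf 1\{d(x,\mathcal C)\le e^{-t}\}$. For $f\in C_c(D)$, write
$$m_{\mathcal C}(f)=N^{-2}\sum_xf(x)Y_x(\mathcal C),\qquad m^t_{\mathcal C}(f)=N^{-2}\sum_xf(x)Y^t_x(\mathcal C).$$
Fix $\eta\in(0,1)$, and call a cluster *large* if its diameter exceeds $\eta$.

**Proposition 9.** *We have*
$$\lim_{t\to\infty}\limsup_{N\to\infty}\ \mathbb E\max_{\mathcal C\text{ large}}|m_{\mathcal C}(f)-m_{\mathcal C}^t(f)|=0.\tag{17}$$
*Let $R_\varepsilon$ be the sum of $m_{\mathcal C}(|f|)$ over the large clusters containing no loop of diameter at least $\varepsilon$. Then*
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\mathbb E R_\varepsilon=0.\tag{18}$$

*Proof.* Take $e^{-t}<\delta''<\delta'<\delta$, with $10\delta<\min(\eta,d(\operatorname{supp}f,\partial D))$.

*Circuits.* For a loop $\gamma$ avoiding $x$, let $O(\gamma)$ be the component of $x$ in $\mathbb G_N\setminus\gamma$. Call $\gamma$ a *circuit* if $\gamma\subset B(x,\delta)$ and $O(\gamma)$ is bounded and contains $B(x,\delta')$. The complement of $O(\gamma)$ is connected.

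If the soup contains circuits, let $\gamma_x$ be the one for which $O(\gamma)$ has the greatest total length, breaking ties by independent labels. Put $O_x=O(\gamma_x)$. A circuit contained in $O(\gamma)$ has a strictly smaller component. So whether $\gamma$ is selected does not depend on the loops contained in $O(\gamma)$. By the Mecke formula, given $\gamma_x$ and the loops not contained in $O_x$, the remaining loops form a soup in $O_x$. If $|x-y|>3\delta$, the same holds jointly for $O_x$ and $O_y$, and the two inner soups are conditionally independent.

Let $S_x$ be the union of $O_x^c$ and the loops not contained in $O_x$. Any such loop that enters $O_x$ meets $\gamma_x$. Hence, inside $O_x$, the closure of the cluster $\mathcal C(\gamma_x)$ is the set $K$ of Section 4 for the data $(O_x,S_x)$.

Let $G_x$ be the event that $\gamma_x$ exists and $S_x$ misses $B(x,\delta'')$.

*The bad part.* For a large cluster $\mathcal C$, both $Y_x(\mathcal C)$ and $Y_x^t(\mathcal C)$ are bounded by a constant times a variable $\bar Y_x(\eta/3)$. The absence of a circuit is a decreasing event. By FKG and Lemma 8, applied with $s=\eta/3$ and with $s=\delta'$, for small $\delta''$ and large $N$ we have
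$$\mathbb E[\bar Y_x(\eta/3);G_x^c]\le C_\eta\,\mathbb P(\text{no circuit})+C_{\delta'}\,|\log\delta''|^{-\theta}.\tag{19}$$
The Brownian soup has loops winding around $x$ in every neighbourhood of $x$. By (C2), we can therefore make (19) arbitrarily small for large $N$, uniformly in $x$ and $t$, by choosing $\delta'$ and then $\delta''$ small.

On $G_x$, a large cluster that enters $B(x,\delta')$ contains $\gamma_x$, whose diameter is at least $\delta'$. Thus (19) proves (18). It also bounds the contribution to (17) of the points where $G_x$ fails.

*The good part.* Put $W_x=\mathbf 1_{G_x}(Y_x-Y_x^t)(\mathcal C(\gamma_x))$. The sum, over large clusters, of the squares of the remaining contributions is
$$N^{-4}\sum_{x,y}f(x)f(y)\,W_xW_y\,I_{xy},\tag{20}$$
where $I_{xy}$ indicates that $\gamma_x$ and $\gamma_y$ lie in the same large cluster.

By Lemma 8 with $s=|x-y|/3$, the pairs with $|x-y|\le3\delta$ contribute at most $C\delta^2\log^2\delta$ to the expectation of (20).

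For $|x-y|>3\delta$, let $\mathcal F$ be generated by $\gamma_x$, $\gamma_y$ and the loops contained in neither $O_x$ nor $O_y$. Then $I_{xy}$ is $\mathcal F$-measurable. Indeed, any part of a chain made of loops inside $O_x$ can be replaced by $\gamma_x$. These loops do not affect the diameter either, because $O_x$ lies in the convex hull of $\gamma_x$. Given $\mathcal F$, the variables $W_x$ and $W_y$ are independent.

On $G_x$, the quantities $T_0$ and $|\rho_{O_x}(x)|=|g-\log N|$ are bounded in terms of $\delta'$ and $\delta''$. Let $a$ be the constant of Section 4 for $(O_x,S_x,x)$.

* For the first choice of $Y_x$, its conditional mean is exactly $a$, by (6).
* For the second choice, its conditional mean is $a+o(1)$, by Proposition 7 at depth $g$.
* The conditional mean of $Y_x^t$ is $a+o(1)$, by Proposition 7 and (1).

The errors are uniform as $N\to\infty$ and then $t\to\infty$. So $\mathbb E[W_x\mid\mathcal F]\to0$ uniformly, and the distant pairs contribute $o(1)$ to the expectation of (20).

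Choose $\delta$, then $\delta'$, then $\delta''$ small. The Cauchy–Schwarz inequality now gives (17). ∎

**Convergence of the measures.** Fix $k$ and $t$. Positive level sets of a distance function have zero area, so (3) gives
$$m^t_{\mathcal C_k^N}(f)\to t^\beta\int f(x)\,\mathbf 1\{d(x,\mathcal C_k)\le e^{-t}\}\,dx .$$
As $t\to\infty$, the right side tends to $c_*\nu_k(f)$ in probability. Since $\eta$ is arbitrary, (17) yields $m_{\mathcal C_k^N}(f)\to c_*\nu_k(f)$ in probability. The supports converge to a compact subset of $D$, so this is the asserted weak convergence.

**Convergence of the fields.** Give the loops independent signs, equal for matched loops, and give each cluster the sign of its largest loop. The cluster signs then have the correct law, and $\mathcal C_k^N$ has sign $\sigma_k$ with probability tending to one.

Put $h_N(x)=\sum_{\mathcal C}\sigma_{\mathcal C}Y_x(\mathcal C)$. Lemma 8 gives
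$$0\le\mathbb E[h_N(x)h_N(y)]=\mathbb E\sum_{\mathcal C}Y_x(\mathcal C)Y_y(\mathcal C)\le C\log^2\Big(e+\frac1{|x-y|+1/N}\Big).\tag{21}$$

Given the loops, the contribution to $\sum_{\mathcal C}\sigma_{\mathcal C}m_{\mathcal C}(f)$ of the clusters other than $\mathcal C_1^N,\dots,\mathcal C_k^N$ is centred. Its variance is the sum of $m_{\mathcal C}(f)^2$ over those clusters. They are of three kinds.

* Clusters of diameter at most $\eta$ contribute at most $C\eta^2\log^2(e/\eta)$ in expectation, by (21).
* Large clusters with no loop of diameter at least $\varepsilon$ contribute at most $R_\varepsilon^2$, which is small in probability by (18).
* Clusters with a loop of diameter at least $\varepsilon$ are all among $\mathcal C_1^N,\dots,\mathcal C_k^N$ with high probability when $k$ and then $N$ are large, by (C2).

Hence $\sum_{\mathcal C}\sigma_{\mathcal C}m_{\mathcal C}(f)\to c_*\sum_k\sigma_k\nu_k(f)=c_*(h_\theta,f)$ in probability.

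By (21), we may replace the lattice sum by $\int h_Nf$. We may also take any $f\in C_c^\infty(\mathbb C)$, since a thin boundary layer contributes little in $L^2$. The same is true of the limit, by Fatou's lemma.

Finally, for $0<\alpha<1$ the squared $H^{-\alpha}$ norm has a nonnegative kernel bounded by $C_\alpha|x-y|^{2\alpha-2}$. So (21) gives $\sup_N\mathbb E\|h_N\|_{H^{-\alpha}}^2<\infty$ for every $\alpha>0$. For distributions supported in a fixed compact set, $H^{-\alpha/2}$ embeds compactly in $H^{-\alpha}$. Convergence against test functions therefore implies convergence in probability in $H^{-\alpha}$. ∎

## 7. Proof of Theorem 3

Positive capacity implies non-polarity by [E, Corollary 1.7], applied in a small disc in $D$ in which $A$ has positive capacity. We prove the converse.

Work with $\mathcal L_{\mathbb D}$ and write $\Lambda=\Lambda_{\mathbb D}$. Put
$$\Sigma=\{|z|\ge1/2\},\qquad Q_0=[-1/5,1/5]^2,\qquad H(A)=\mathbb P(A\leftrightarrow\Sigma).$$
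By Theorem 2 and Möbius invariance, $H(B(x,e^{-t}))\asymp t^{-\beta}$ for large $t$, uniformly in $x\in Q_0$.

The main point is that the events $\{A\leftrightarrow\Sigma\}$ for nearby sets are much more correlated than FKG alone shows.

**Lemma 10.** *For large $t$, $x\in Q_0$ and compact sets $A,A'\subset B(x,e^{-t})$,*
$$\mathbb P(A\leftrightarrow\Sigma,\ A'\leftrightarrow\Sigma)\ge c\,t^\beta H(A)H(A').$$

*Proof.* Put $B_j=B(x,e^{-jt/4})$ for $1\le j\le4$, and $J(A)=\mathbb P(A\leftrightarrow\partial B_3)$.

Consider the four increasing events that $A\leftrightarrow\partial B_3$, that $A'\leftrightarrow\partial B_3$, that $B_4\leftrightarrow\Sigma$, and that some loop in $B_3\setminus\overline B_4$ surrounds $B_4$. Together they connect both sets to $\Sigma$. By FKG,
$$\mathbb P(A\leftrightarrow\Sigma,\ A'\leftrightarrow\Sigma)\ge c\,t^{-\beta}J(A)J(A').$$
It therefore suffices to prove
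$$H(A)\le C\,t^{-\beta}J(A).\tag{22}$$

We first show that, for closed sets $F\subset B_1^c$ and $F'\subset\overline B_3$,
$$\Lambda(F,F')\le C\,\Lambda(F,\overline B_3)\,\Lambda(B_1^c,F').\tag{23}$$
Let $Q$ be the kernel on $\partial B_2$ of Brownian motion killed on $\partial\mathbb D$, run until it hits $F$ and then until it returns to $\partial B_2$. Define $Q'$ in the same way with $F'$. By (L2) and cyclicity of the trace,
$$\Lambda(F,F')=\sum_{n\ge1}\tfrac1n\operatorname{tr}(QQ')^n.$$

As functions of the starting point, both kernels are nonnegative and harmonic in $B_1\setminus\overline B_3$. Positive harmonic functions on the punctured plane are constant. By compactness, the kernels thus vary by a factor $1+o(1)$ on $\partial B_2$ as $t\to\infty$, uniformly in $F$ and $F'$.

Let $p(F)$ and $p'(F')$ be their total masses from a fixed starting point. Then
$$p(F)\le p(B_1^c)=\tfrac12+o(1),\qquad p'(F')\le p'(\overline B_3)=\tfrac23+o(1).$$
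Since $\operatorname{tr}(QQ')^n=\big((1+o(1))\,p(F)p'(F')\big)^n$, we get $\Lambda(F,F')\asymp p(F)p'(F')$. This proves (23), and shows that all the masses in it are bounded. By monotone convergence, (23) extends to countable unions of closed sets.

Let $F$ be the union of $\Sigma$ and the loops joined to it by chains avoiding $\overline B_1$. Let $F'$ be the union of $A$ and the loops joined to it by chains contained in $B_3$. These two sets are independent of each other, and of the loops that meet both $\overline B_1$ and $B_3^c$.

Now $\Sigma\leftrightarrow\overline B_1$ exactly when a loop meets $F$ and $\overline B_1$. Likewise, $A\leftrightarrow\partial B_3$ exactly when a loop meets $F'$ and $B_3^c$. Given $F$ and $F'$, these events have probabilities
$$\pi_1=1-e^{-\theta\Lambda(F,\overline B_1)},\qquad\pi_2=1-e^{-\theta\Lambda(B_3^c,F')}.$$
Both are necessary for $A\leftrightarrow\Sigma$. Either one loop meets both $F$ and $F'$, or the two events are realised by disjoint classes of loops. So
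$$\mathbb P(A\leftrightarrow\Sigma\mid F,F')\le\theta\Lambda(F,F')+\pi_1\pi_2.$$

The factor $\Lambda(F,\overline B_3)$ in (23) is at most $\min(C,\Lambda(F,\overline B_1))\le C'\pi_1$. Similarly, the other factor is at most $C'\pi_2$. Hence
$$H(A)\le C\,\mathbb E[\pi_1]\,\mathbb E[\pi_2]=C\,H(\overline B_1)\,J(A),$$
which gives (22). ∎

**Construction of a measure of finite energy.** Bisect $Q_0$ repeatedly, alternating between vertical and horizontal cuts. This gives a binary tree of closed boxes, whose diameter at level $j$ is of order $2^{-j/2}$.

Put $k_j=c_0(1+j)^\beta$ with $c_0$ small. For compact sets $A,A'$ in one box of level $j$,
$$H(A\cup A')\le H(A)+H(A')-2k_jH(A)H(A').\tag{24}$$
This follows from Lemma 10 for large $j$, and from FKG for the remaining $j$. Taking $A'=A$ gives $2k_jH(A)\le1$.

Now let $A$ be compact in the interior of $Q_0$, and fix $n$. Call the level-$n$ boxes that meet $A$ *leaves*. For a box $Q$, let $H_Q$ be the value of $H$ on the union of the leaves below $Q$. For a measure $\nu$ on the leaves, put
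$$\mathcal E(\nu)=\sum_{I,I'}k_{|I\wedge I'|}\,\nu(I)\nu(I'),$$
where $|I\wedge I'|$ is the level of the last common ancestor.

We claim that the leaves below each box $Q$ carry a measure $\nu_Q$ of mass $H_Q$ with $\mathcal E(\nu_Q)\le H_Q$. For a leaf this follows from $k_nH_Q\le1$.

Let $Q$ have level $j$ and children $Q_1,Q_2$ for which the claim holds. Put $s=H_{Q_1}+H_{Q_2}$ and $d=2k_jH_{Q_1}H_{Q_2}$. We may assume $s>0$. Define $\nu_Q=(H_Q/s)(\nu_{Q_1}+\nu_{Q_2})$. By (24), $H_Q\le s-d$, so
$$\mathcal E(\nu_Q)\le H_Q^2\,\frac{s+d}{s^2}\le H_Q\,\frac{(s-d)(s+d)}{s^2}\le H_Q.$$
This proves the claim.

Let $p_A$ be the probability that $A$ meets the closure of a cluster that meets $\Sigma$, and suppose $p_A>0$. The leaves cover a neighbourhood of $A$, so $H_{Q_0}\ge p_A$. Normalise $\nu_{Q_0}$ to a probability measure $\nu^{(n)}$, placed at the centres of the leaves. Summation by parts gives
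$$\sum_{j\le n}(1+j)^{\beta-1}\sum_{Q\text{ of level }j}\nu^{(n)}(Q)^2\le C\,\mathcal E(\nu^{(n)})\le C/p_A .$$

Each box of level $j$ is within distance $2^{-j/2}$ of boundedly many others. So the $\nu^{(n)}\otimes\nu^{(n)}$-measure of $\{|x-y|\le2^{-j/2}\}$ is at most a constant times the inner sum. Therefore
$$\iint\min\big(\log(e+|x-y|^{-1}),\,n\big)^\beta\,\nu^{(n)}(dx)\,\nu^{(n)}(dy)\le C/p_A.$$
Any weak limit of $\nu^{(n)}$ is supported on $A$ and has energy at most $C/p_A$. We conclude that
$$p_A\le C\,\mathrm{Cap}(A).\tag{25}$$

Finally, let $D$ be any bounded domain. Positivity of capacity is invariant under similarities, so we may assume that $\overline D$ lies in the interior of $Q_0$. Suppose that $A$ meets the closure of a cluster of $\mathcal L_D$ with positive probability. Given $\mathcal L_D$, with positive probability some loop of $\mathcal L_{\mathbb D}\setminus\mathcal L_D$ joins that cluster to $\Sigma$. Thus $p_A>0$, and (25) gives $\mathrm{Cap}(A)>0$. ∎
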